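\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bN}{\beta\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}

\title{Monochromatic Pairwise Sums and Products\\ in Two-Colorings of $\N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Finite configurations that mix sums and products are known to appear in one piece of every finite partition of $\N=\{1,2,\dots\}$. Moreira \cite{Mo17} proved this for $\{x,x+y,xy\}$, and a proof for all the sums and products of $k$ numbers has recently been announced \cite{Op26}. For infinite configurations the picture is different. Erd\H{o}s \cite{Er77} asked the following question: if $\N$ is divided into two classes, is there an infinite sequence $a_1<a_2<\dots$ whose pairwise sums $a_i+a_j$ and pairwise products $a_ia_j$ all lie in the same class?

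The known results on a single infinite sequence in an arbitrary coloring are negative. Hindman showed that two colors can prevent a sequence from having all its finite sums and products monochromatic \cite{Hi80}. He also showed that a larger finite number of colors can prevent this even for pairwise sums and products \cite{Hi84}; a short proof is in \cite{HIL23}. On the positive side, Li and Su \cite[Section 14]{LS26} found such sequences in some special sets. The closest result to ours is due to Zhang and Zhuge \cite{ZZ26}: every finite coloring admits two disjoint infinite sets $A,B$ with $(A+B)\cup AB$ monochromatic. As far as we know, the question with one sequence and two classes has remained open. We answer it affirmatively.

\begin{main}
For every partition $\N=C_1\cup C_2$ there are an index $t\in\{1,2\}$ and an infinite sequence $a_1<a_2<\dots$ such that
\[
a_i+a_j\in C_t\quad\text{and}\quad a_ia_j\in C_t\qquad\text{for all } i<j .
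\]
\end{main}

By Hindman's theorem the statement fails for general finite partitions. In this it resembles Owings's sumset problem, whose two-color case was settled in \cite{HL26}. We make no claim on the color of the terms $a_i$.

We use the number of colors in only one way. If a coloring $c:\N\to\{-1,1\}$ is a counterexample, then $c(n+x)=-c(nx)$ whenever $n$ and $x$ have nearly the same pattern of colors around them and $x$ is infinitely larger than $n$. We prove that this identity forces $c$ to be locally constant on an additive compact group, and then to be almost everywhere continuous on a multiplicative one. On the identity component of the second group the identity produces functions that almost change sign under squaring, and this leads to a contradiction.

Several ideas come from earlier work. Lemma \ref{rect} is the contrapositive of an extraction argument of the kind used by Kra, Moreira, Richter and Robertson \cite{KMRR24}. The space of limits of affine patterns, and the use of Host--Kra theory after moving a factor from one variable to the other (a device going back to K\'atai \cite{Ka86}), appear in \cite{ZZ26}, although we need no result of that paper. Obtaining open sets from convolutions is Steinhaus's argument, used for sumsets in \cite{BBF10}.

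The paper has six sections. Section 1 lists the results that we quote and proves the basic identity. Section 2 gives the additive structure of a counterexample. Section 3 shows that the limit objects can be approximated by suitable integers. Section 4 gives the multiplicative structure, and Section 5 concludes the proof. Section 6 contains two questions.

\section{Preliminaries}

\subsection{Notation and known results}

We put $e(t)=e^{2\pi it}$ and $\Gamma=(\Q_{>0},\cdot)$. Compact groups carry their Haar probability. A map from $\N$ to a compact Hausdorff space and its continuous extension to $\bN$ have the same name, and $\lim_{Q\to q}$ is the limit along the ultrafilter $q$. For a measure preserving action of $\Gamma$ we write $U_rf=f(r\,\cdot)$. A vector $f$ is \emph{weakly mixing} if it is orthogonal to all eigenvectors. This holds if and only if $r\mapsto|\langle U_rf,f\rangle|$ has mean zero on $\Gamma$, and then the same is true of $|\langle U_rf,f'\rangle|$ for every $f'$.

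\begin{thm}[Furstenberg; see \cite{FW96}]\label{furst}
Let $(X,\xi,T)$ be ergodic, with Kronecker group $Y_1$, and let $a\ne b$ be positive integers. For bounded $h_0,h_1,h_2$, with conditional expectations $\tilde h_i$ on $Y_1$, the Ces\`aro limit of $\int h_0\cdot T^{an}h_1\cdot T^{bn}h_2\,d\xi$ is
\[
\iint\tilde h_0(v)\,\tilde h_1(v+aw)\,\tilde h_2(v+bw)\,dv\,dw .
\]
\end{thm}

\begin{thm}[Host--Kra {\cite[Sections 3, 4 and 9]{HK05}}]\label{hk}
An ergodic system $(X,\xi,T)$ has a factor $Y_2=Y_1\times L$, an extension of its Kronecker factor by a \emph{connected} compact abelian group $L$, with the following property. If $h$ is real and bounded and $\E(h|Y_2)=0$, then $h\otimes h$ is orthogonal to the Kronecker factor of almost every ergodic component of $\xi\times\xi$.
\end{thm}

For multiplicative functions bounded by $1$, let
\[
\mathbb D(f,g;N)^2=\sum_{\ell\le N,\ \ell\text{ prime}}\frac{1-\operatorname{Re}f(\ell)\overline{g(\ell)}}{\ell}.
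\]
We use the triangle inequality for $\mathbb D$ and the following standard fact: for $|t|\le N^2$, $\mathbb D(1,n^{it};N)$ stays bounded if and only if $|t|\log N$ does.

\begin{thm}[Matom\"aki--Radziwi{\l}{\l}--Tao {\cite[Theorem 1.7]{MRT15}}]\label{mrt}
Let $\psi$ be multiplicative with $|\psi|\le1$. Suppose that $\inf_{|t|\le N}\mathbb D(\psi,\chi_0(n)n^{it};N)\to\infty$ for every Dirichlet character $\chi_0$. Then, for every real $\theta$,
\[
\lim_{H\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|\frac1H\sum_{h\le H}\psi(n+h)e(\theta h)\Big|=0 .
\]
\end{thm}

\begin{lem}\label{conv}
Let $f,f'$ be measurable functions from a compact abelian group to $[0,1]$, with $f>0$ a.e.\ on $\{f'>0\}$. Then the continuous function $f*f'$ satisfies $(f*f')(w^2)>0$ for a.e.\ $w\in\{f'>0\}$.
\end{lem}

\begin{proof}
Suppose that the set $P$ of points $w$ with $f(w)f'(w)>0$ and $(f*f')(w^2)=0$ has positive measure. Using an approximate identity we find a symmetric neighborhood $O$ of $1$ and $w\in P$ with $|P\cap wO|>|O|/2$. Then $wv$ and $wv^{-1}$ both lie in $P$ for a set of $v$ of positive measure. So $(f*f')(w^2)>0$, a contradiction.
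\end{proof}

\subsection{The basic identity}

{\bfseries Convention:} Until the end of Section 5, $c:\N\to\{-1,1\}$ is a counterexample to the Main Theorem.

\begin{defn}
Let $S$ be $\N$ or $2\N$. The {\bfseries profile} of $x\in S$ is
\[
\pi(x)=(c(ax+n))_{a\in\N,\ n\in S\cup\{0\}} .
\]
We denote by $P_S$ the compact set of limit points of $\pi(x)$ as $x\to\infty$ in $S$.
\end{defn}

\begin{lem}\label{rect}
There are a countable Borel partition $P_S=\bigcup_jF_j$, clopen sets $O_j\supseteq F_j$ and integers $n_j$ such that, if $E_j=\{n\in S\mid n\ge n_j,\ \pi(n)\in O_j\}$, then
\begin{equation}\label{basic}
p(1,n)=-p(n,0)\qquad\text{for all }p\in F_j,\ n\in E_j .
\end{equation}
\end{lem}

\begin{proof}
Let $p\in P_S$. Suppose that there are $x_k\to\infty$ with $\pi(x_k)\to p$ and $p(1,x_k)=p(x_k,0)$. We may assume that this common value is a constant $\sigma$. Passing to a subsequence, for $k<l$ we have $c(x_l+x_k)=p(1,x_k)=\sigma$ and $c(x_kx_l)=p(x_k,0)=\sigma$, against the choice of $c$.

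So for every $p$ there are a clopen $O\ni p$ and $n_0$ such that $p(1,n)=-p(n,0)$ whenever $n\ge n_0$ and $\pi(n)\in O$. There are countably many pairs $(O,n_0)$, and each of them works for a closed set of points $p$. It remains to make these sets disjoint.
\end{proof}

\section{The Additive Structure of a Counterexample}

In this section we show that, along almost every additive orbit, $c$ is a locally constant function on a compact group, outside a null set.

\subsection{The space $X$}

Let $\mu$ be the limit of the logarithmic averages $\frac1{\log N}\sum_{n\le N}f(n)/n$ along a fixed nonprincipal ultrafilter. We regard $\mu$ as a probability on $\bN$. It is invariant under $T:n\mapsto n+1$, and $\mu(aA)=\mu(A)/a$.

Let $\A$ be the countable Boolean algebra generated by $c^{-1}(1)$ and the finite sets, and closed under images and preimages by the maps $n\mapsto an+b$ ($a\ge1$, $b\ge0$). By Bessel's inequality there is a countable subgroup $\Theta\le\R/\Z$ such that:
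\begin{enumerate}
\item $\theta\in\Theta$ whenever $\int1_A(n)e(\theta n)\,d\mu\ne0$ for some $A\in\A$;
\item $\theta\in\Theta$ whenever $a\theta\in\Theta$ for some $a\in\N$.
\end{enumerate}
Let $Z$ be the dual of $\Theta$, written additively. It is a compact metrizable torsion-free group in which the integers are dense, and $aZ$ is an open subgroup of index $a$.

Let $X\subseteq\{0,1\}^{\A}\times Z$ be the set of limit points of $((1_A(n))_{A\in\A},n)$, and let $z:X\to Z$ be the projection. The coloring $c$, the profile $\pi$ (with $S=\N$) and the measure $\mu$ pass to $X$. Every $A\in\A$ gives a clopen subset of $X$, which we also call $A$. The shift $T$ is a homeomorphism of $X$, and $x\mapsto ax$ is a homeomorphism onto the clopen set $aX$.

Let $\Xi$ be the compact metrizable space of $T$-invariant probabilities on $X$. Each of them projects to the Haar measure of $Z$. We write the ergodic decomposition of $\mu$ as $\int\xi\,dm_0(\xi)$, and $\xi(x)$ is the component of $x$.

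\begin{defn}
A function $f$ on $X$ is {\bfseries $\xi$-constant near} $w\in Z$ if it is $\xi$-a.e.\ constant on $z^{-1}(O)$ for some open $O\ni w$. If $c$ is $\xi$-constant near $w$, the constant is denoted by $C(w,\xi)$. Otherwise $C(w,\xi)$ is undefined.
\end{defn}

The partial function $C$ is Borel, and $C(\cdot,\xi)$ is locally constant on an open set. We will often use the following consequence:
\begin{equation}\label{lc}
\text{if }w_k\to w\text{ and }C(w,\xi)\text{ is defined, then }C(w_k,\xi)=C(w,\xi)\text{ eventually.}
\end{equation}

\subsection{Local constancy}

\begin{prop}\label{three}
Let $\xi\in\Xi$ be ergodic, $F\subseteq X$ Borel, $E\in\A$, and let $a\neq b$ be positive integers. Let $f_1,f_2:X\to\{-1,1\}$ be Borel, with
\[
f_1(T^{an}x)=f_2(T^{bn}x)\qquad\text{for all }x\in F\text{ and all integers }n\in E.
\]
Then, for $\mu\times\xi$-a.e.\ $(\alpha,x)\in E\times F$, $f_1$ is $\xi$-constant near $z(x)+az(\alpha)$.
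\end{prop}

\begin{proof}
For a triple $h=(h_0,h_1,h_2)$ of bounded real functions, put
\[
I_n(h)=\int h_0\cdot T^{an}h_1\cdot T^{bn}h_2\,d\xi .
\]
We can compute the Ces\`aro limit of $I_n(h)I_n(h')$ by applying Theorem \ref{furst} to the functions $h_i\otimes h_i'$ on the ergodic components of $\xi\times\xi$. This has two consequences.

(a) If $\E(h_i|Y_2)=0$ for some $i$, then $I_n(h)\to0$ in density, by Theorem \ref{hk}.

(b) If the $h_i$ are functions on $Y_2$ and $R$ is the rotation by some $u\in L$, then $I_n(h_0,R^ah_1,R^bh_2)-I_n(h)\to0$ in density. In fact, the ergodic components of $Y_2\times Y_2$ are determined by the difference of the two coordinates in $Y_1$. So $R\times\mathrm{id}$ preserves almost every component, and it acts on its Kronecker group as a translation by some $t$. The substitution $w\mapsto w+t$ in Theorem \ref{furst} shows that the limit of $I_n(h)I_n(h')$ does not change when $h$ is replaced by $(h_0,R^ah_1,R^bh_2)$. Now expand the square of the difference.

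Define a measure $\sigma$ on $Y_2^3$ by $\int h_0\otimes h_1\otimes h_2\,d\sigma=\int1_E(n)I_n(h)\,d\mu(n)$. Its marginals are bounded by the measure of $Y_2$. By (b), and since rotations commute with $T$, it is invariant under the rotations by $(s,s+au,s+bu)$, for $s,u\in L$. Let $\varphi_0,\varphi_1,\varphi_2$ be the conditional expectations of $1_F,f_1,f_2$ on $Y_2$, and let $\psi_0,\psi_1,\psi_2$ be those on $Y_1$.

\medskip
{\bfseries Claim:} For $\sigma$-a.e.\ $(x_0,x_1,x_2)$, if $\psi_0(x_0)>0$ then $\psi_1(x_1)=\psi_2(x_2)\in\{-1,1\}$.
\medskip

By the hypothesis and (a), $\int\varphi_0(x_0)(1-\varphi_1(x_1)\varphi_2(x_2))\,d\sigma=0$. By invariance and Fubini's theorem, for $\sigma$-a.e.\ triple and a.e.\ $s$ with $\varphi_0(x_0+s)>0$ we have
\[
\varphi_1(x_1+s+au)=\varphi_2(x_2+s+bu)\in\{-1,1\}\qquad\text{for a.e. }u\in L.
\]
If $\psi_0(x_0)>0$, these $s$ form a set of positive measure. Since $L$ is connected, its dual is torsion-free, and the level sets of its nontrivial characters are null. Suppose that $\varphi_1(x_1+\cdot)$ has a nonzero Fourier coefficient at $\vartheta_1$. Comparing expansions in $u$, we get a character $\vartheta_2$ such that $\vartheta_1^a=\vartheta_2^b$ and $\vartheta_1/\vartheta_2$ is constant on a set of positive measure. So $\vartheta_1=\vartheta_2$, and $\vartheta_1$ is trivial because $a\ne b$. Hence $\varphi_1$, and then $\varphi_2$, are constant on the two fibers, with the same value $\pm1$. This proves the claim.

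Choose the origin of $Y_1$ so that $z$ induces a homomorphism $Y_1\to Z$, and call $H$ its kernel. By property 2 of $\Theta$ the dual of $H$ is torsion-free, so $H$ is connected. Let $\tau\in Y_1$ be the rotation element, and let $d(w)$ be the density of the image of $\mu|_E$ under $n\mapsto n\tau$. By property 1 of $\Theta$, $d$ is $H$-invariant. The projection of $\sigma$ to $Y_1^3$ is the image of $d(w)\,dv\,dw$ under $(v,w)\mapsto(v,v+aw,v+bw)$. Consider the continuous functions
\begin{align*}
\Phi(v)&=\int\psi_0(v-aw)\,d(w)\,dw,\\
\Phi'(v)&=\int\psi_0(v-aw)\,\psi_2(v+(b-a)w)\,d(w)\,dw .
\end{align*}
By the claim, $\psi_1=\Phi'/\Phi\in\{-1,1\}$ a.e.\ on the open set $\{\Phi>0\}$. Since $H$ is divisible, $\Phi$ is $H$-invariant. Since $H$ is connected, $\Phi'/\Phi$ is constant on the $H$-cosets in $\{\Phi>0\}$. Moreover $f_1=\psi_1$ a.e.\ where $|\psi_1|=1$. So $f_1$ is $\xi$-constant near every point in the image of $\{\Phi>0\}$ in $Z$. Finally, $\Phi(v+aw)>0$ for a.e.\ $(v,w)$ with $\psi_0(v)d(w)>0$, which gives the conclusion.
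\end{proof}

\begin{thm}\label{add}
For $m_0$-a.e.\ $\xi$, $C(w,\xi)$ is defined for a.e.\ $w\in2Z$.
\end{thm}

\begin{proof}
Apply Lemma \ref{rect} with $S=\N$, fix $j$, and put $E=E_j\in\A$ and $F=\pi^{-1}(F_j)\subseteq X$. Then $F\subseteq E$, and $c(x+n)=-c(nx)$ for $x\in F$ and integers $n\in E$. Let
\[
R=\{(\alpha,x)\in F\times F\mid C(z(\alpha)+z(x),\xi(x))\text{ is undefined}\}.
\]
For $r=u/v\ne1$ in lowest terms, the map $S_r(\alpha,x)=(\alpha/r,rx)$ from $uX\times vX$ to $vX\times uX$ preserves $\mu\times\mu$.

\medskip
{\bfseries Claim:} $R\cap S_r^{-1}(F\times F)$ is null.
\medskip

Let $F'=\{x\in F\cap vX\mid rx\in F\}$. If $x\in F'$ and $n,n/r\in E$, then $c(x+n)=c(rx+n/r)$, since both are equal to $-c(nx)$. Fix $0\le d<u$ and write $n=u(uk+d)$. Put $f_1(x)=c(x+ud)$. Put $f_2(x)=c(rx+vd)$ on $vX$, and $f_2=1$ elsewhere. The identity becomes
\[
f_1(T^{u^2k}x)=f_2(T^{v^2k}x),
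\]
for $x\in F'$ and $k$ in the set $\{k\mid u(uk+d),\,v(uk+d)\in E\}\in\A$. The claim follows by applying Proposition \ref{three} to every ergodic component and every $d$.

By the claim, the images $S_\ell(R\cap(\ell X\times X))$, for $\ell$ prime, are pairwise disjoint up to null sets. So $\sum_\ell(\mu\times\mu)(R\cap(\ell X\times X))\le1$. The events $\ell X$ are independent and $\sum1/\ell=\infty$, so almost every point lies in infinitely many of them. Hence $R$ is null.

Let $f$ and $f_\xi$ be the densities of the images in $Z$ of $\mu|_F$ and $\xi|_F$. Since $R$ is null, for a.e.\ $\xi$ the function $C(\cdot,\xi)$ is defined a.e.\ on $\{f*f_\xi>0\}$. For a.e.\ $\xi$ we also have $f>0$ a.e.\ on $\{f_\xi>0\}$. By Lemma \ref{conv}, the set $\{f*f_\xi>0\}$ contains $2w$ for a.e.\ $w\in\{f_\xi>0\}$. As $j$ varies, the sets $\{f_\xi>0\}$ cover almost all of $Z$, and the theorem follows.
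\end{proof}

\section{Dilations and Approximating Integers}

In this section we fix a point of $Z$ and an ergodic measure on $\Xi$, and we produce integers that imitate them. We also control the position of these integers in the finite quotients of $\Gamma$.

For $a\in\N$ and $\xi\in\Xi$, let $a\xi$ be the average of the images of $\xi$ under the maps $x\mapsto ax+n$, $0\le n<a$. The map $\xi\mapsto a\xi$ is an affine homeomorphism of $\Xi$ that fixes $\mu$; its inverse is obtained by conditioning on $aX$ and dividing by $a$. So we have an action of $\Gamma$ on $\Xi$ that preserves $m_0$.

By Theorem \ref{add} and Fubini's theorem we can fix $z_0\in Z$ such that, for $m_0$-a.e.\ $\xi$, the values $C(Qz_0+n,\xi)$ are defined for all even $Q>0$ and even $n\ge0$. For $O$ in a fixed countable base of $Z$ and $E\in\A$, let
\[
\Xi(O,E)=\{\eta\in\Xi\mid\eta(z^{-1}(O)\setminus E)=0\}.
\]
Let $\Xi_0$ be the set of those $\eta$ such that:
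\begin{itemize}
\item $C(Qz_0+n,r\eta)$ is defined for all $Q,n$ as above and all $r\in\Gamma$;
\item $\eta$ belongs to no $m_0$-null set $\Xi(O,E)$.
\end{itemize}
Then $m_0(\Xi_0)=1$. We fix a $\Gamma$-ergodic component $m$ of $m_0$ with $m(\Xi_0)=1$.

\begin{lem}\label{indep}
Let $\psi$ be a character of $\Gamma$ of finite order, and let $\theta\in\R$. The conditional expectation of $\psi(n)e(\theta n)$ on the $T$-invariant sets of $(\bN,\mu)$ is constant.
\end{lem}

\begin{proof}
Suppose first that, for some Dirichlet character $\chi_0$, the primes with $\psi(\ell)\ne\chi_0(\ell)$ satisfy $\sum1/\ell<\infty$. Replacing $\psi(\ell)$ with $\chi_0(\ell)$ at all large primes, and discarding the multiples of high powers of the other primes, we see that $\psi$ is a limit in $L^1(\mu)$ of periodic functions. So $\psi(n)e(\theta n)$ is a limit of trigonometric polynomials, for which the statement is clear.

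Otherwise we check the hypothesis of Theorem \ref{mrt}. Fix $\chi_0$. The function $f=\psi\overline{\chi_0}$ satisfies $f(\ell)^d=1$ for some $d$ and all large primes $\ell$. Suppose that $\mathbb D(f,n^{it};N)$ is bounded along a sequence with $N\to\infty$ and $|t|\le N$. Then so is $\mathbb D(1,n^{idt};N)$, hence $t=O(1/\log N)$. It follows that $\mathbb D(f,1;N)$ is bounded, which is the first case. So Theorem \ref{mrt} applies. Its conclusion passes to logarithmic averages, and by the mean ergodic theorem the conditional expectation is $0$.
\end{proof}

\begin{prop}\label{approx}
Let $\chi$ be a homomorphism from $\Gamma$ to a compact metrizable abelian group $K$, with identity component $K^0$. There are $g_0\in K$ and Borel maps $\gamma_k:\Xi_0\to\N$ such that, for every $\eta\in\Xi_0$, as $k\to\infty$:
\begin{enumerate}
\item $\gamma_k(\eta)\to\infty$, and $\gamma_k(\eta)\to z_0$ in $Z$;
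\item for all even $Q>0$ and even $n\ge0$, eventually $c(Q\gamma_k(\eta)+n)=C(Qz_0+n,Q\eta)$;
\item $\chi(\gamma_k(\eta))$ converges to a point $g(\eta)\in g_0K^0$.
\end{enumerate}
Given any map $\iota$ from $\N$ to a compact metric space, we can also require that $\iota(\gamma_k(\eta))$ converges.
\end{prop}

\begin{proof}
Choose $q_0\in\bN$ in the support of $\mu$ with $z(q_0)=z_0$, and put $g_0=\chi(q_0)$. Let $K_k$ be open subgroups decreasing to $K^0$.

Fix $\eta$ and $k$, and let $E\in\A$ be the set of $\gamma$ such that $c(Q\gamma+n)=C(Qz_0+n,Q\eta)$ for all even $Q,n\le k$. The image of $\eta$ under $x\mapsto Qx+n$ is absolutely continuous with respect to $Q\eta$. So $\eta\in\Xi(O,E)$ for some basic $O\ni z_0$ of diameter less than $1/k$. By the definition of $\Xi_0$, the $T$-invariant set $X'=\{x\mid\xi(x)\in\Xi(O,E)\}$ has positive $\mu$-measure. Almost every point of $X'\cap z^{-1}(O)$ lies in $E$.

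Let $h\ge0$ be continuous on $Z$, supported in $O$, with $h(z_0)>0$. The function $h(n)1_{g_0K_k}(\chi(n))$ has positive $\mu$-integral, because it is positive at $q_0$. It is a uniform limit of linear combinations of the functions in Lemma \ref{indep}, so its integral over the preimage of $X'$ in $\bN$ is positive too. Hence infinitely many integers $\gamma\in E\cap O$ satisfy $\chi(\gamma)\in g_0K_k$.

Let $\gamma_k(\eta)$ be the least integer $\gamma\ge k$ in $E$, at distance less than $1/k$ from $z_0$, with $\chi(\gamma)\in g_0K_k$. To make $\chi(\gamma_k(\eta))$ and $\iota(\gamma_k(\eta))$ converge, we pass to a subsequence that depends on $\eta$ in a Borel way. This is done by choosing successively the first ball, in finer and finer finite covers, that contains infinitely many of the remaining terms.
\end{proof}

\section{The Multiplicative Structure of a Counterexample}

For even $Q$ we define three functions on $(\Xi,m)$ with values in $\{-1,1\}$:
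\[
A_Q=C(Qz_0,\cdot),\qquad B_Q=U_Q^{-1}A_Q,\qquad G_Q=U_QA_Q .
\]
Thus $G_Q(\eta)$ is the eventual color of $Q\gamma_k(\eta)$. In this section we prove that, for typical $Q$, the function $B_Q$ depends almost continuously on the position of $Q$ in a compactification of $\Gamma$.

\subsection{A system of ultrafilters}

Consider the nonprincipal ultrafilters $q$ along which $Q\to0$ and $Qz_0\to0$ in $Z$. They form a nonempty compact set, by recurrence in $Z^2$. Each of them contains the multiples of every integer. Since $Z$ is torsion-free, $\Gamma$ acts on this set by multiplication. We fix an ergodic invariant Radon probability $\rho$ on it, and we call $\Sigma$ the support of $\rho$.

Integration against $\rho$ defines an invariant mean on $\Gamma$. Since $q\mapsto\lim_{Q\to q}|\langle U_Q^{\pm1}f,f'\rangle|$ is continuous, in every unitary representation of $\Gamma$ we have:
\begin{equation}\label{wm}
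\text{if $f$ is weakly mixing and $q\in\Sigma$, then $U_Q^{\pm1}f\to0$ weakly as $Q\to q$.}
\end{equation}

For $\eta\in\Xi_0$ define $\pi_Q(\eta)\in\{-1,1\}^{\Gamma\times(2\N\cup\{0\})}$ by
\[
\pi_Q(\eta)(r,n)=C(rQz_0+n,\,rQ\eta)\quad\text{if }rQ\in2\N,
\]
and by $\pi_Q(\eta)(r,n)=1$ otherwise. For even $Q$, its restriction to $r\in\N$ is the limit of the profiles $\pi(Q\gamma_k(\eta))$, with $S=2\N$. For $q\in\Sigma$, let $\nu_q$ be the weak limit, as $Q\to q$, of the law of
\[
(\eta,\ Q\eta,\ Q^2\eta,\ \pi_Q(\eta)),\qquad\eta\sim m .
\]
We call the four coordinates $(\eta,\xi,\zeta,p)$. The first three always have law $m$. So the weak convergence extends to products of bounded Borel functions of $\eta$, $\xi$, $\zeta$ with a continuous function of $p$.

Let $\Omega$ be the space of tuples $(q,\eta,\xi,\zeta,p)$, with the measure $\nu=\int\delta_q\times\nu_q\,d\rho(q)$. We also regard $\nu_q$ as a measure on the fiber over $q$. The action
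\[
r(q,\eta,\xi,\zeta,p)=(rq,\ \eta,\ r\xi,\ r^2\zeta,\ p(r\,\cdot,\cdot))
\]
maps $\nu_q$ to $\nu_{rq}$ and preserves $\nu$. Put $c_0=p(1,0)$, so that $U_nc_0=p(n,0)$. By \eqref{lc}, and since $Qz_0\to0$, for even $n$ we have
\begin{equation}\label{sum}
p(1,n)=C(n,\xi)\quad\text{$\nu$-a.e.\ where the right side is defined.}
\end{equation}

We apply Proposition \ref{approx} with $K$ trivial and $\iota(n)=U_nc_0$, in the weak topology of the separable space spanned by the orbit of $c_0$. This gives a Borel family of weak limits
\[
u_\eta=\lim_kU_{\gamma_k(\eta)}c_0\in L^2(\nu).
\]

From now on $F_j,O_j,E_j$ are given by Lemma \ref{rect} with $S=2\N$. We view the $F_j$ as subsets of $\Omega$, through the restriction of $p$ to $r\in\N$. They form a partition modulo every $\nu_q$. Let $\Lambda_j(q)\subseteq\Xi$ be the set where the $\eta$-marginal of $\nu_q|_{F_j}$ has positive density with respect to $m$.

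\begin{lem}\label{key}
For every $q\in\Sigma$, every $j$ and $m$-a.e.\ $\eta_0\in\Lambda_j(q)$,
\[
\lim_{Q\to q}\int_{QF_j}|u_{\eta_0}+B_Q(\xi)|\,d\nu=0 .
\]
\end{lem}

\begin{proof}
Suppose that $Q$ is even and that the restriction of $\pi_Q(\eta_1)$ lies in $O_j$. Then $n=Q\gamma_k(\eta_1)\in E_j$ for large $k$, so $U_nc_0=-p(1,n)$ on $F_j$ by \eqref{basic}. As $k\to\infty$ we have $n\to Qz_0$ in $Z$. By \eqref{sum} and \eqref{lc} we get $U_Qu_{\eta_1}=-A_Q(\xi)$ on $F_j$, that is,
\[
u_{\eta_1}=-B_Q(\xi)\quad\text{on }QF_j .
\]

By separability, for a.e.\ $\eta_0\in\Lambda_j(q)$ and every $\delta>0$, the set $J$ of points $\eta_1\in\Lambda_j(q)$ with $\|u_{\eta_1}-u_{\eta_0}\|_2<\delta$ has positive measure. As $Q\to q$, the measure of the set of $\eta_1\in J$ with $\pi_Q(\eta_1)\in O_j$ tends to $\nu_q(\eta\in J,\ p\in O_j)>0$. So such an $\eta_1$ exists for all $Q$ in a member of $q$, and the limit is at most $\delta$.
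\end{proof}

\subsection{Continuity on a compact group}

Put $W(q)=\bigcup_j(F_j\cap\{\eta\in\Lambda_j(q)\})$, so that $\nu_q(W(q))=1$.

\begin{defn}
A Borel set $D\subseteq\Sigma$ of positive measure is an {\bfseries $\varepsilon$-cell} if $\nu_{q'}(W(q))\ge1-\varepsilon$ for all $q,q'\in D$.
\end{defn}

For every $\varepsilon>0$, almost all of $\Sigma$ is covered by countably many $\varepsilon$-cells. In fact, the maps $q\mapsto\Lambda_j(q)$ are Borel maps to the separable measure algebra of $m$. So we can cut $\Sigma$ into countably many pieces on each of which, for some $M$,
\[
\nu_q\Big(\bigcup_{j\le M}F_j\Big)\ge1-\frac\varepsilon2
\qquad\text{and}\qquad
\sum_{j\le M}m(\Lambda_j(q)\triangle\Lambda_j(q'))\le\frac\varepsilon2 .
\]

Let $\chi$ be, for the moment, the canonical map from $\Gamma$ to its Bohr compactification. Its extension to $\Sigma$ sends $\rho$ to the Haar measure. By ergodicity, every eigenfunction in $L^2(\rho)$ is a multiple of a character of $\chi(q)$. Let $f_D$ be the density of the image of $\rho|_D$ under $\chi$. By \eqref{wm}, $1_{QD}$ tends weakly to $f_D(\chi(\cdot)/\chi(q))$ as $Q\to q$. So, for $q_i\in D_i$,
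\begin{align*}
J(q_1,q_2)&:=\lim_{Q_1\to q_1}\lim_{Q_2\to q_2}\rho(Q_1D_1\cap Q_2D_2)\\
&\phantom{:}=\int f_{D_1}\Big(\frac w{\chi(q_1)}\Big)f_{D_2}\Big(\frac w{\chi(q_2)}\Big)dw .
\end{align*}

\begin{lem}\label{compare}
If $D_1,D_2$ are $\varepsilon$-cells, $q_i\in D_i$ and $J(q_1,q_2)>0$, then
\[
\lim_{Q_1\to q_1}\lim_{Q_2\to q_2}\|B_{Q_1}-B_{Q_2}\|_1\le4\varepsilon .
\]
\end{lem}

\begin{proof}
Put $W=Q_1W(q_1)\cap Q_2W(q_2)$. For $q\in Q_1D_1\cap Q_2D_2$ we have $\nu_q(W)\ge1-2\varepsilon$, and $\xi$ has law $m$ under $\nu_q$. Hence
\[
\rho(Q_1D_1\cap Q_2D_2)\,\big(\|B_{Q_1}-B_{Q_2}\|_1-4\varepsilon\big)\le\int_W|B_{Q_1}(\xi)-B_{Q_2}(\xi)|\,d\nu .
\]
The coordinate $\eta$ is $\Gamma$-invariant. So, up to a null set, $W$ is covered by those sets $Q_1F_j\cap Q_2F_l$ for which $m(\Lambda_j(q_1)\cap\Lambda_l(q_2))>0$. For each such pair $(j,l)$, choose one $\eta_0$ for which Lemma \ref{key} holds both for $(q_1,j)$ and for $(q_2,l)$. The triangle inequality shows that the integral over $Q_1F_j\cap Q_2F_l$ tends to $0$. The pairs with $\max(j,l)>M$ contribute at most $4\sum_{j>M}\nu(F_j)$ in total. So the right side tends to $0$.
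\end{proof}

\begin{thm}\label{mult}
There are a compact metrizable abelian group $K$, a homomorphism $\chi:\Gamma\to K$ with dense image, a Borel set $K_*\subseteq K$ of full measure, and a continuous map $B:K_*\to L^1(m)$ such that:
\begin{enumerate}
\item every eigenvalue of $(\Xi,m)$ factors through $\chi$;
\item for $y\in K_*$ and $\delta>0$ there is a neighborhood $O$ of $y$ such that $\lim_{Q\to q}\|B_Q-B(y)\|_1\le\delta$ for all $q\in\Sigma$ with $\chi(q)\in O$.
\end{enumerate}
Moreover $\chi(\Sigma)=K$, and each $B(y)$ takes values in $\{-1,1\}$.
\end{thm}

\begin{proof}
For $q\in D$ we have $J(q,q)=\int f_D^2>0$. By Lemma \ref{compare}, the limit $b(q)=\lim_{Q\to q}B_Q$ exists in norm for a.e.\ $q$. The map $b$ is measurable, since the weak limit is weakly continuous in $q$.

For each $\varepsilon\in\{1,1/2,1/3,\dots\}$, fix a countable family of $\varepsilon$-cells, covering almost all of $\Sigma$, such that $b$ is defined on each of them and has oscillation at most $\varepsilon$ there. Choose a value $b_D$ of $b$ on each cell $D$. Countably many characters generate the spectra of all the $f_D$ and the eigenvalues of $(\Xi,m)$. Let $K$ be the corresponding quotient of the Bohr compactification. The image of $\rho$ in $K$ is the Haar measure, so $\chi(\Sigma)=K$.

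For a cell $D$, put $O_D=\{y\in K\mid(f_D*f_D)(y^2)>0\}$. This set is open, and by Lemma \ref{conv} it contains $\chi(q)$ for a.e.\ $q\in D$. Let $D'$ be a cell in the same family. For a.e.\ $q'\in D'$, the point $y'=\chi(q')$ lies in the closed support of the measure $f_{D'}\,dw$. If also $y'\in O_D$, then
\[
\int_DJ(q,q')\,d\rho(q)=\int(f_D*f_D)(y'w)\,f_{D'}(w)\,dw>0 .
\]
So $J(q,q')>0$ for some $q\in D$, and Lemma \ref{compare} gives
\[
\lim_{Q\to q'}\|B_Q-b_D\|_1\le5\varepsilon .
\]
This holds for a.e.\ $q'$ in the open set $\chi^{-1}(O_D)$. The left side is continuous in $q'$ and $\Sigma$ is the support of $\rho$, so it holds for all $q'\in\Sigma\cap\chi^{-1}(O_D)$.

Let $K_*=\bigcap_\varepsilon\bigcup_DO_D$, where $D$ ranges over the family of $\varepsilon$-cells. For $y\in K_*$, the functions $b_D$ with $y\in O_D$ converge as $\varepsilon\to0$. Their limit $B(y)$ satisfies property 2, and this property implies that $B$ is continuous.
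\end{proof}

\subsection{Reduction to the Kronecker factor}

Let $\K$ be the Kronecker factor of the $\Gamma$-system $(\Xi,m)$.

\begin{prop}\label{kron}
For every $y\in K_*$, $B(y)$ is $\K$-measurable.
\end{prop}

\begin{proof}
We first observe that $\xi$ and $\zeta$ are independent under $\nu$. Their joint law is invariant under $(\xi,\zeta)\mapsto(r\xi,r\zeta)$, because $m$ is invariant. It is invariant under $(\xi,\zeta)\mapsto(r\xi,r^2\zeta)$, because $\nu$ is invariant. So it is invariant under $(\xi,\zeta)\mapsto(\xi,r\zeta)$, and it equals $m\times m$ by ergodicity.

Let $\mathcal H\subseteq L^2(\nu)$ be the closed span of the functions $\psi(q)f(\zeta)$, where $\psi$ is a character of $\Gamma$ and $f$ is bounded. This space is invariant. Since $\pi_Q(\eta)(1,0)=B_Q(Q^2\eta)$, we have $c_0=B(\chi(q))(\zeta)$. So $c_0\in\mathcal H$, and hence $u_{\eta_0}\in\mathcal H$ for all $\eta_0$.

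If $b'\in L^\infty(m)$ is orthogonal to $\K$ and $h=\psi(q)f(\zeta)b'(\xi)$, independence gives
\[
|\langle U_rh,h\rangle|\le\|f\|_2^2\,|\langle U_rb',b'\rangle| .
\]
So $h$ is weakly mixing, and therefore so is $u_{\eta_0}b'(\xi)$.

Let $q\in\Sigma$ with $\chi(q)\in K_*$. Put $b=B(\chi(q))$, $b'=b-\E(b|\K)$ and $w=bb'$. Then $w\ge0$ and $\int w\,dm=\|b'\|_2^2$. Let $w_q\ge0$ be the weak limit of $U_Qw$ as $Q\to q$; it has the same integral. If $\nu_q(F_j)>0$, choose $\eta_0$ as in Lemma \ref{key}. By that lemma and \eqref{wm},
\[
\int_{F_j}w_q(\xi)\,d\nu=\lim_{Q\to q}\int_{QF_j}b(\xi)b'(\xi)\,d\nu=-\lim_{Q\to q}\int_{QF_j}u_{\eta_0}b'(\xi)\,d\nu=0 .
\]
So $w_q$ vanishes a.e.\ on the set $\Lambda_j'$ where the $\xi$-marginal of $\nu|_{F_j}$ has positive density. For a.e.\ $q$ we have $\nu_q(F_j\cap\{\xi\notin\Lambda'_j\})=0$ for all $j$. For such $q$,
\[
\|b'\|_2^2=\sum_j\int_{F_j}w_q(\xi)\,d\nu_q=0 .
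\]
This proves the statement for a.e.\ $y$, and by continuity for all $y\in K_*$.
\end{proof}

The action of $\Gamma$ on $L^2(\K)$ extends to a strongly continuous action $V$ of $K$, with $V_{\chi(r)}=U_r$. The operators $V_y$ preserve the $L^1$ and $L^2$ norms and the class of $\{-1,1\}$-valued functions. For $y\in K_*$ we put
\[
G(y)=V_{y^2}B(y).
\]
The map $G$ is continuous on $K_*$. By Theorem \ref{mult}, for $y\in K_*$ and $\delta>0$ there is an open set $O(y,\delta)\ni y$ such that
\begin{equation}\label{Gcont}
\lim_{Q\to q}\|G_Q-G(y)\|_1\le\delta\qquad\text{for all }q\in\Sigma\text{ with }\chi(q)\in O(y,\delta).
\end{equation}
We take the first such set in a countable base, so that it depends measurably on $y$. If $\chi(q)=y\in K_*$, then $G_Q\to G(y)$ and $A_Q\to V_y^{-1}G(y)$ in $L^1$ as $Q\to q$.

\section{Proof of the Main Theorem}

\subsection{A functional equation at every point of $K$}

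We now apply Proposition \ref{approx} again, to the group $K$ of Theorem \ref{mult}, and we use the resulting $\gamma_k$, $g$ and $g_0$. Let $\mathcal P_1,\mathcal P_2,\dots$ be increasing finite partitions of $(\Xi,m)$, with atoms of positive measure, that generate the $\sigma$-algebra modulo $m$.

\begin{defn}
A pair $(y',y)\in K^2$ is {\bfseries admissible} if $y'\in K_*$ and $y'g(\eta)y\in K_*$ for a.e.\ $\eta$. In this case we put
\[
\Delta_l(y',y)=\E\,\big|\,V_{y/y'}G(y')(\eta)+G(y'g(\eta')y)(\eta)\,\big| ,
\]
where $\eta$ has law $m$, and $\eta'$ is chosen according to $m$ conditioned on the atom of $\mathcal P_l$ containing $\eta$.
\end{defn}

The first term will be the color of a sum and the second the color of a product. It is important that in the next proposition $y$ need not belong to $K_*$.

\begin{prop}\label{feq}
If $y_i\to y$ in $K$, the pairs $(y_i,y)$ are admissible and $l_i\to\infty$, then $\Delta_{l_i}(y_i,y)\to0$.
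\end{prop}

\begin{proof}
Let $\eta$ have law $m$. Given $\eta$, choose the points $\eta_i$ independently, according to $m$ conditioned on the atom of $\mathcal P_{l_i}$ containing $\eta$. Consider the random signs
\[
s_i=V_{y/y_i}G(y_i)(\eta),\qquad t_i=G(y_ig(\eta_i)y)(\eta).
\]
Suppose that the statement fails. Passing to a subsequence, we may assume that $l_i$ increases and that $\Pr(s_i=t_i)\ge\varepsilon>0$ for all $i$. Put $\delta_i=2^{-i}\min\{m(P)\mid P\in\mathcal P_{l_i}\}$.

Choose $q_j\in\Sigma$ with $\chi(q_j)=y_j$. We choose an even $Q_j$ in a sufficiently small member of $q_j$, then a sufficiently large $k_j$, and we put
\[
x_j=Q_j\gamma_{k_j}(\eta_j).
\]
By Proposition \ref{approx} and \eqref{lc}, we can arrange the following.
\begin{enumerate}
\item[(i)] $Q_jz_0\to0$, $\chi(Q_j)\to y$, and $\|A_{Q_j}-V_{y_j}^{-1}G(y_j)\|_1\le\delta_j$.
\item[(ii)] For every $n\in\N$ and every $f$ in a countable dense subset of $L^1(m)$, hence for every $f\in L^1(m)$,
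\[
\|G_{nQ_j}-f\|_1-\lim_{Q\to q_j}\|G_{nQ}-f\|_1\to0\qquad(j\to\infty).
\]
\item[(iii)] With probability at least $1-\delta_j$, all of the following hold:
\begin{itemize}
\item $x_j>j$ and $\chi(x_j)y\in O(y_jg(\eta_j)y,\delta_j)$;
\item $c(nx_j)=G_{nQ_j}(\eta_j)$ and $c(n+x_j)=C(Q_jz_0+n,Q_j\eta_j)$ for all $n\in2\N$ with $n\le j$;
\item $C(x_j,\cdot)$ is defined and equals $A_{Q_j}$ outside a set of $m$-measure at most $\delta_j$.
\end{itemize}
\end{enumerate}
For $i<j$, let $\mathcal E_{ij}$ be the event that $c(x_i+x_j)\neq s_i$ or $c(x_ix_j)\ne t_i$.

\medskip
{\bfseries Claim:} $\limsup_{j}\Pr(\mathcal E_{ij})\le4\cdot2^{-i}$.
\medskip

Condition on a value of $\eta_i$ for which (iii) holds at $i$. This fixes the even integer $n=x_i$, the point $y'=y_ig(\eta_i)y$, and the atom $P\in\mathcal P_{l_i}$ containing $\eta_i$. Under this conditioning, $\eta$ and each $\eta_j$ with $j>i$ have law $m(\cdot|P)$. So (iii) holds at $j$ with probability tending to $1$. By martingale convergence, $\Pr(f(\eta_j)\ne f(\eta))\to0$ for every fixed $\{-1,1\}$-valued $f$.

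We start with the products. We have $nq_j\in\Sigma$ and $\chi(nq_j)\to\chi(n)y\in O(y',\delta_i)$. By \eqref{Gcont} and (ii), $\limsup_j\|G_{nQ_j}-G(y')\|_1\le\delta_i$. So $c(nx_j)\ne t_i$ with probability at most $\delta_i/m(P)+o(1)$.

For the sums, \eqref{lc}, (i) and (iii) show that $C(Q_jz_0+n,\cdot)$ agrees with $V_{y_i}^{-1}G(y_i)$ outside a set of measure $2\delta_i+o(1)$. Moreover $U_{Q_j}V_{y_i}^{-1}G(y_i)\to V_{y/y_i}G(y_i)$ in $L^1$. So $c(n+x_j)\ne s_i$ with probability at most $2\delta_i/m(P)+o(1)$. Adding the probability that (iii) fails at $i$, and using Fatou's lemma, we get the claim.

By the claim there is an infinite set $I$ of indices such that $\Pr(\mathcal E_{ij})\le5\cdot2^{-i}$ for all $i<j$ in $I$, and $\sum_{i\in I}5\cdot2^{-i}<\varepsilon/2$. Call $j\in I$ \emph{good} if $s_j=t_j$ and no event $\mathcal E_{ij}$ with $i\in I$, $i<j$ occurs. Each $j\in I$ is good with probability at least $\varepsilon/2$. So, with positive probability, infinitely many indices are good. Also $x_j\to\infty$ almost surely, by (iii).

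For good indices $i<j$ we have $c(x_i+x_j)=s_i=t_i=c(x_ix_j)$. Passing to a subsequence on which $x_i$ increases and $s_i$ is constant, we contradict the choice of $c$.
\end{proof}

\subsection{The contradiction}

Let $K^1=g_0^{-1}K^0$, with its $K^0$-invariant probability. Since $K^0$ is connected, squaring is onto in $K^0$. So, for every $\eta$, the map $y\mapsto g(\eta)y^2$ is a measure preserving map of $K^1$.

Call $k\in K$ \emph{regular} if $ky\in K_*$ for a.e.\ $y\in K^1$. The regular elements form a $K^0$-invariant set of full measure. For regular $k$ we put
\[
\varphi_k(y)=G(ky)\qquad(y\in K^1),
\]
and we view $\varphi_k$ as a $\{-1,1\}$-valued function on $K^1\times(\Xi,\K)$. We consider three kinds of operators on functions on this space:
\begin{itemize}
\item $V_k$, for $k\in K$, acting in the second variable;
\item $R_\lambda\varphi(y)=\varphi(\lambda y)$, for $\lambda\in K^0$, so that $R_\lambda\varphi_k=\varphi_{\lambda k}$;
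\item $\displaystyle M_l\varphi(y)=\sum_{P\in\mathcal P_l}\E(1_P|\K)\cdot\frac1{m(P)}\int_P\varphi(g(\eta')y^2)\,dm(\eta')$.
\end{itemize}
The first two are commuting isometries of $L^1$, and $M_l$ is a contraction of $L^1$. If $|\varphi|\le1$, then
\begin{equation}\label{comm}
\|V_kM_l\varphi-M_lV_k\varphi\|_1\le\sum_{P\in\mathcal P_l}\|V_k\E(1_P|\K)-\E(1_P|\K)\|_1 .
\end{equation}
For fixed $l$, the right side tends to $0$ as $k\to1$.

\begin{lem}\label{two}
The following limits hold.
\begin{enumerate}
\item[(I)] $\|V_k^{-1}\varphi_k+M_l\varphi_k\|_1\to0$, as $l\to\infty$ and $k\to1$ through regular elements.
\item[(II)] For fixed regular $k$, $\|\varphi_k+M_l\varphi_{kh}\|_1\to0$, as $l\to\infty$ and $h\to k$ with $h$ and $kh$ regular.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to argue along sequences. For regular $k$, the pair $(ky,y)$ is admissible for a.e.\ $y\in K^1$. Averaging in $\eta'$ and taking conditional expectations on $\K$, we see that the norm in (I) is at most $\int_{K^1}\Delta_l(ky,y)\,dy$. This tends to $0$ by Proposition \ref{feq} and dominated convergence.

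In the same way, the pairs $(hy,ky)$ give $\|V_{k/h}\varphi_h+M_l\varphi_{kh}\|_1\to0$. Since $G$ is continuous on $K_*$, we have $V_{k/h}\varphi_h\to\varphi_k$, and (II) follows.
\end{proof}

Fix a sequence of regular elements $k_n\to1$.

\begin{lem}\label{equi}
There are $j_n\to\infty$ with $\|\varphi_{k_n}+M_{j_n}\varphi_{k_n}\|_1\to0$. Moreover $\|R_{\lambda_n}\varphi_{k_n}-\varphi_{k_n}\|_1\to0$ for every sequence $\lambda_n\to1$ in $K^0$.
\end{lem}

\begin{proof}
We omit the index $n$, and we write $\approx$ when the difference tends to $0$ in $L^1$. By (II) we can choose $l\to\infty$ and $h\to1$, with $h$ and $kh$ regular, and with $h$ so close to $k$ that
\[
\varphi_k\approx-M_l\varphi_{kh},\qquad\varphi_{\lambda k}\approx-M_l\varphi_{\lambda^2kh},\qquad V_h\varphi_k\approx V_k\varphi_k .
\]
By (I) applied to $kh$, we have $V_{kh}^{-1}\varphi_{kh}\approx-M_l\varphi_{kh}\approx\varphi_k$. So
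\begin{equation}\label{step}
\varphi_{kh}\approx V_{kh}\varphi_k .
\end{equation}
Let $j\to\infty$ so slowly that the right side of \eqref{comm}, for $M_j$ and $V_{kh}$, tends to $0$. Using \eqref{step}, \eqref{comm}, and (I) for $kh$ and for $k$, we obtain
\[
\varphi_k\approx-M_j\varphi_{kh}\approx-M_jV_{kh}\varphi_k\approx-V_{kh}M_j\varphi_k\approx V_h\varphi_k\approx V_k\varphi_k .
\]
Together with (I), this gives $\varphi_k\approx-M_j\varphi_k$. Together with \eqref{step}, it gives $\varphi_{kh}\approx\varphi_k$.

The same argument applies to the pair $(\lambda k,\lambda h)$, and it gives $\varphi_{\lambda^2kh}\approx\varphi_{\lambda k}$. Therefore
\[
R_{\lambda^2}\varphi_k\approx R_{\lambda^2}\varphi_{kh}\approx R_\lambda\varphi_k ,
\]
and we conclude by applying $R_\lambda^{-1}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
All the functions involved are bounded by $1$, so Lemma \ref{equi} also holds in $L^2$. We identify $K^1$ with $K^0$ through $w=g_0y$. The map $y\mapsto g(\eta)y^2$ becomes $w\mapsto(g(\eta)/g_0)w^2$.

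For a character $\psi$ of $K^0$, let $a_n(\psi)$ be the norm in $L^2(m)$ of the $\psi$-th Fourier coefficient of $\varphi_{k_n}$. Then $\sum_\psi a_n(\psi)^2=1$.

\medskip
{\bfseries Claim:} $a_n(\psi)\to0$ for every $\psi$.
\medskip

For $f\in L^2(\K)$, the operator $M_j$ maps $\psi(w)f$ to $\psi^2(w)f'$, with $|f'|\le|f|$, and with $f'=f$ if $\psi$ is trivial. Since $M_{j_n}\varphi_{k_n}+\varphi_{k_n}\to0$, we get $a_n(1)\to0$.

The dual of $K^0$ is torsion-free, so $\psi\mapsto\psi^2$ is injective. Hence the coefficient of $M_{j_n}\varphi_{k_n}$ at $\psi^2$ has norm $a_n'(\psi)\le a_n(\psi)$, and $\sum_\psi a'_n(\psi)^2=\|M_{j_n}\varphi_{k_n}\|_2^2\to1$. So $a_n(\psi)-a_n'(\psi)\to0$. We also have $a_n'(\psi)-a_n(\psi^2)\to0$, and therefore
\[
a_n(\psi)-a_n(\psi^2)\to0 .
\]
If $\psi$ is nontrivial, the characters $\psi,\psi^2,\psi^4,\dots$ are distinct. It follows that $\limsup_na_n(\psi)^2\le1/N$ for every $N$, which proves the claim.

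By Lemma \ref{equi}, there is a neighborhood $O$ of $1$ in $K^0$ such that $\|R_\lambda\varphi_{k_n}-\varphi_{k_n}\|_2\le1/2$ for all $\lambda\in O$ and all large $n$. So the average of $R_\lambda\varphi_{k_n}$ over $\lambda\in O$ has norm at least $1/2$. But the square of this norm is
\[
\frac1{|O|^2}\sum_\psi\Big|\int_O\psi\Big|^2a_n(\psi)^2 ,
\]
which tends to $0$ by the claim, since $\sum_\psi|\int_O\psi|^2<\infty$. This contradiction shows that no counterexample $c$ exists.
\end{proof}

\section{Further Studies}

Our argument starts from the exact identity \eqref{basic}. If we also ask that the terms of the sequence have the common color, as Erd\H{o}s suggested, a counterexample satisfies only a one-sided version of that identity, and the proof of Theorem \ref{add} does not apply.

\medskip
{\bfseries Question 1:} Does every two-coloring of $\N$ admit an infinite sequence such that all the numbers $a_i$, $a_i+a_j$ and $a_ia_j$, for $i<j$, have the same color?
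\medskip

The proof also uses two special features of the integers: the connectedness of the group $L$ in Theorem \ref{hk}, and Lemma \ref{indep}. The analogue of that lemma fails in $\mathbb F_q[t]$, where $(-1)^{\deg x}$ is a multiplicative character that is constant on short intervals.

\medskip
{\bfseries Question 2:} Does the Main Theorem hold in $\mathbb F_q[t]$?

\begin{thebibliography}{KMRR24}

\bibitem[BBF10]{BBF10} M. Beiglb\"ock, V. Bergelson, A. Fish, \emph{Sumset phenomenon in countable amenable groups}, Adv. Math. 223 (2010), 416--432.

\bibitem[Er77]{Er77} P. Erd\H{o}s, \emph{Problems and results on combinatorial number theory III}, in: Number Theory Day, Lecture Notes in Math. 626, Springer, 1977, 43--72.

\bibitem[FW96]{FW96} H. Furstenberg, B. Weiss, \emph{A mean ergodic theorem for $\frac1N\sum_{n=1}^Nf(T^nx)g(T^{n^2}x)$}, in: Convergence in Ergodic Theory and Probability, de Gruyter, 1996, 193--227.

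\bibitem[Hi80]{Hi80} N. Hindman, \emph{Partitions and sums and products---two counterexamples}, J. Combin. Theory Ser. A 29 (1980), 113--120.

\bibitem[Hi84]{Hi84} N. Hindman, \emph{Partitions and pairwise sums and products}, J. Combin. Theory Ser. A 37 (1984), 46--60.

\bibitem[HIL23]{HIL23} N. Hindman, M.-R. Ivan, I. Leader, \emph{Some new results on monochromatic sums and products in the rationals}, New York J. Math. 29 (2023), 301--322.

\bibitem[HK05]{HK05} B. Host, B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

\bibitem[HL+26]{HL26} W. Huang, Z. Lian, S. Shao, R. Xiao, L. Xu, S. Zhang, \emph{An affirmative answer to Owings's sumset question}, arXiv:2607.17333.

\bibitem[Ka86]{Ka86} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.

\bibitem[KMRR24]{KMRR24} B. Kra, J. Moreira, F. K. Richter, D. Robertson, \emph{A proof of Erd\H{o}s's $B+B+t$ conjecture}, Commun. Amer. Math. Soc. 4 (2024), 480--494.

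\bibitem[LS26]{LS26} S. Li, Y. Su, \emph{Solutions to several problems on infinite sumset configurations}, arXiv:2610.39637.

\bibitem[Mo17]{Mo17} J. Moreira, \emph{Monochromatic sums and products in $\N$}, Ann. of Math. 185 (2017), 1069--1090.

\bibitem[MRT15]{MRT15} K. Matom\"aki, M. Radziwi{\l}{\l}, T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015), 2167--2196.

\bibitem[Op26]{Op26} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, 2026.

\bibitem[ZZ26]{ZZ26} H. Zhang, Y. Zhuge, \emph{Infinite sets with monochromatic sums and products}, arXiv:2612.32334.

\end{thebibliography}

\end{document}
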